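\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.85in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
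\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fF}{\mathfrak F}
\DeclareMathOperator{\diverge}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability of solitary viscous traveling waves]{Stability of solitary traveling wave solutions to the free boundary incompressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability of solitary traveling waves on a horizontally infinite layer of viscous incompressible fluid with gravity and surface tension, in any dimension, over a no-slip or Navier-slip bottom. Although the linearized problem has no spectral gap, we show that its eigenvalues decide stability. A smooth solitary wave of any amplitude and any nonzero speed is nonlinearly asymptotically stable if it has no eigenvalue in the closed right half-plane, and it is nonlinearly unstable if it has one in the open right half-plane. We also prove, with no spectral hypothesis and uniformly in the slip parameter, the asymptotic stability of small waves of every nonzero speed and of slow waves of arbitrarily large amplitude.
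\end{abstract}

\maketitle

\section{Introduction}

A localized force or stress moving at constant speed across a layer of viscous fluid carries a solitary wave along with it. Such waves were constructed for the free boundary Navier-Stokes equations by Leoni-Tice \cite{LT}, and over a slipping bottom by Koganemaru-Tice \cite{KT}. To our knowledge it has remained open, even for small waves, whether they attract nearby solutions of the dynamic problem. The known stability theorems concern periodic waves and rest on an exponential decay that is unavailable on an infinite layer. In this paper we answer the question in the presence of surface tension. We prove the principle of linearized stability for solitary waves of any size, and we prove unconditional stability for two classes of waves, one small and one large.

\subsection{Problem formulation}

Let $n\ge2$ and $d=n-1$, and normalize the density, viscosity and equilibrium depth to one. We work in a frame moving with velocity $\gamma e_1$, where $\gamma\ne0$, and write $D_t=\p_t-\gamma\p_1$. The fluid occupies $\Omega_h=\{(x',x_n):0<x_n<1+h(t,x')\}$ and obeys
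\begin{equation}\label{NS}
\begin{cases}
D_tv+v\cdot\nabla v+\diverge S(q,v)=\ff,\quad \diverge v=0,&\text{in }\Omega_h\\
D_th=v\cdot\mathcal N,\quad S(q,v)\mathcal N=(\fg h-\sigma\mathcal H(h)+\phi)\mathcal N+\cT\mathcal N,&\text{on }\{x_n=1+h\}\\
v_n=0,\quad \alpha\p_nv'=v',&\text{on }\Sigma_0=\{x_n=0\}.
\end{cases}
\end{equation}
Here $v$ is the velocity relative to the bottom, $q$ is the pressure less its hydrostatic part, and $S(q,v)=qI-\mathbb Dv$ with $\mathbb Dv=\nabla v+\nabla v^T$. The normal is $\mathcal N=(-\nabla h,1)$, and the mean curvature is $\mathcal H(h)=\diverge\mathsf n(\nabla h)$ with $\mathsf n(y)=y/\sqrt{1+|y|^2}$. The gravity $\fg>0$ and surface tension $\sigma>0$ are arbitrary. The slip parameter $\alpha$ lies in $[0,1]$, and $\alpha=0$ is the no-slip condition.

The applied pressure $\phi(x')$, bulk force $\ff(x)$ and symmetric stress $\cT(x)$ do not depend on time. We assume that $\phi\in H^\infty(\R^d)$ and that $\ff,\cT\in H^\infty(\R^d\times(0,L))$ for every $L$, where $H^\infty=\bigcap_kH^k$. A \emph{smooth solitary wave} is a time-independent solution with $v\in H^\infty(\Omega_h)$ whose surface $h=\zeta_0$ satisfies
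\begin{equation}\label{zeta}
\zeta_0\in C_0(\R^d),\qquad\nabla\zeta_0\in H^\infty,\qquad\min\zeta_0>-1 .
\end{equation}

\subsection{Previous work}

The stability of the flat equilibrium of an infinite layer is due to Beale \cite{Be}, and Beale-Nishida \cite{BeN} found the algebraic decay rates. Guo-Tice \cite{GT} treated the problem without surface tension.

The existence theory for viscous traveling waves began with \cite{LT}. It now includes several layers \cite{ST1}, inclined and periodic configurations \cite{KT1}, Navier slip \cite{KT}, vanishing wave speed \cite{ST2} and heat conduction \cite{CT}. Bores and roll waves on an incline were constructed by Stevenson-Tice \cite{ST3} and Abraham-Wheeler \cite{AW}. Experiments with a moving pressure source on deep water show both steady depressions and time-periodic shedding of waves \cite{DCDA}, so stability should not be expected for every wave.

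Nguyen-Tice \cite{NT} proved the stability of small periodic waves for Darcy flow, and Brownfield-Nguyen \cite{BrN} that of large, slow periodic waves. The closest result to ours is that of Banihashemi-Nguyen \cite{BN}. They construct large periodic waves for the Stokes and Navier-Stokes equations and prove asymptotic stability for the Stokes dynamics. Our results include inertia and concern solitary waves, and the first of them is not perturbative. For Navier-Stokes flow in the whole space, where there is also no spectral gap, an eigenvalue criterion was given by Deuring-Neustupa \cite{DN}.

\subsection{Reformulation in a fixed domain}

Let $\Omega=\R^d\times(0,1)$ and $\Sigma_1=\{x_n=1\}$. Fix $\zeta_0$ as in \eqref{zeta} and a smooth $\varphi$ on $[0,1]$ that vanishes near $0$ and satisfies $\varphi(1)=1$ and $\inf(1+\zeta_0\varphi')>0$. For $h=\zeta_0+\eta$, let $\bar\eta$ be the smoothing extension \eqref{ext}, and set
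\[
\Phi=\zeta_0\varphi+\bar\eta,\quad\fF(x)=x+\Phi e_n,\quad J=1+\p_n\Phi,\quad\mathcal A=(\nabla\fF)^{-T},\quad M=J^{-1}\nabla\fF .
\]
As in \cite{KT}, the map $\fF$ is the identity near $\Sigma_0$. As in \cite{Be}, we define $u$ by $v\circ\fF=Mu$. Then $\diverge u=0$, and $v\cdot\mathcal N=u_n$ on $\Sigma_1$. A subscript $0$ on $\Phi,J,M$ refers to $\eta=0$.

Let $V$ consist of the solenoidal $w\in H^1(\Omega)$ with $w_n=0$ on $\Sigma_0$, and set
\[
\norm w_V^2=\norm w_{H^1}^2+\alpha^{-1}\norm w_{L^2(\Sigma_0)}^2 .
\]
If $\alpha=0$, we require $w=0$ on $\Sigma_0$ and omit all terms containing $\alpha^{-1}$. Fix a solenoidal reference velocity $u_0\in H^\infty(\Omega)$ that obeys the conditions on $\Sigma_0$ and has normal component $-\gamma\p_1\zeta_0$ on $\Sigma_1$. Write $u=u_0+w$ and $X=(w,\eta)$. Testing with $(M\psi)\circ\fF^{-1}$ turns \eqref{NS} into
\begin{equation}\label{flat}
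w(t)\in V,\qquad D_t\eta=w_n\text{ on }\Sigma_1,\qquad\Xi(X)=0,
\end{equation}
where for $\psi\in V$
\begin{multline}\label{Xi}
\langle\Xi(X),\psi\rangle=\int_\Omega M^T\big[JD_t(Mu)+(u-D_t\Phi\,e_n)\cdot\nabla(Mu)-J\,\ff\circ\fF\big]\cdot\psi+\int_\Omega\Theta:\nabla(M\psi)\\
+\frac1\alpha\int_{\Sigma_0}u\cdot\psi+\fg\int_\Omega\nabla h\cdot\psi'+\int_{\Sigma_1}(\phi-\sigma\mathcal H(h))\psi_n+M^T(\cT\circ\fF)\mathcal N\cdot\psi .
\end{multline}
Here $\Theta=J\,\mathbb D_{\mathcal A}(Mu)\mathcal A$, with $(\mathbb D_{\mathcal A}y)_{ij}=\mathcal A_{jk}\p_ky_i+\mathcal A_{ik}\p_ky_j$. We write $\Theta_0[w]$ for the same expression with $\eta=0$ and $w$ in place of $u$. Conversely, for solutions of \eqref{flat} in the spaces below, de Rham's theorem supplies a pressure with which \eqref{NS} holds almost everywhere.

\subsection{Main results and discussion}

Fix an integer $s>d/2$. Let $\Lambda=(1-\Delta')^{1/2}$ and $H^{r,k}=\{f:\Lambda^rf\in H^k(\Omega)\}$. The phase space is
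\[
\cD=\{(w,\eta):\Lambda^sw\in V,\ \eta\in H^{s+2}(\R^d)\},\qquad\norm X_\cD=\norm{\Lambda^sw}_V+\norm\eta_{H^{s+2}} .
\]
We use two spaces of pairs subject to the constraints $w\in V$, $D_t\eta=w_n$ on $\Sigma_1$, and $\alpha\p_nw'=w'$ on $\Sigma_0$. The space $\bX_\st$ consists of time-independent pairs with $\hat\eta\in L^1_{\mathrm{loc}}$, and $\bX_\dec$ of pairs on $t\ge0$ with $\eta\in C([0,\infty);H^{s+2})$. Their norms, required to be finite, are
\begin{align*}
\norm X_{\bX_\st}&=\norm w_{H^{s,2}}+\norm{\nabla\eta}_{H^{s+3/2}},\\
\norm X_{\bX_\dec}&=\norm w_{L^2_tH^{s,2}}+\norm{\p_tw}_{L^2_tH^{s,0}}+\norm{\nabla\eta}_{L^2_tH^{s+3/2}}+\norm\eta_{L^\infty_tH^{s+2}} .
\end{align*}

\begin{defn}\label{def}
A time-independent solution $X_*$ of \eqref{flat} is \emph{asymptotically stable, with radius $\delta$ and constant $C$}, if the following hold whenever $\norm{X^\ini}_\cD\le\delta$.
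\begin{enumerate}
\item There is a global solution $X_*+X$ with $X\in\bX_\dec$ and $X(0)=X^\ini$. It is unique among solutions with this regularity on bounded time intervals.
\item We have $\sup_t\norm{X(t)}_\cD+\norm X_{\bX_\dec}\le C\norm{X^\ini}_\cD$, and $\norm{X(t)}_\cD\to0$ as $t\to\infty$.
\end{enumerate}
\end{defn}

Given a smooth solitary wave, we take it as the reference $(u_0,\zeta_0)$, so that $\Xi(0)=0$. We call $\lambda$, with $\Re\lambda\ge0$, an \emph{eigenvalue} if the linearization of \eqref{flat} at $0$ has a nonzero solution $e^{\lambda t}(w,\eta)$ with $w\in V$, $\nabla\eta\in H^{1/2}$ and $\hat\eta\in L^1_{\mathrm{loc}}$. For $\lambda\neq0$ this forces $\eta\in H^{3/2}$. For $\lambda=0$ it places $\eta$ in the anisotropic space of \cite{LT,KT}.

\begin{thm}[Proved in Section \ref{sec:pf1}]\label{main1}
Consider any smooth solitary wave, with $n\ge2$, $\gamma\ne0$ and $\alpha\in[0,1]$. The following hold.
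\begin{enumerate}
\item If there is no eigenvalue with $\Re\lambda\ge0$, then the wave is asymptotically stable.
\item If there is an eigenvalue with $\Re\lambda>0$, then the wave is unstable: \eqref{flat} has a nonzero solution on $(-\infty,0]$ with $\norm{X(t)}_\cD\to0$ as $t\to-\infty$.
\end{enumerate}
\end{thm}

The second theorem has no spectral hypothesis. Let $N=3s+10$, let $\norm\cdot_N$ be the $H^N$ norm on $\R^d\times(0,2+\norm{\zeta_0}_{L^\infty})$, and let $E$ be the solenoidal extension \eqref{ext}.

\begin{thm}[Proved in Section \ref{sec:pf2}]\label{main2}
Let $\Gamma>0$, let $\zeta_0\in H^\infty(\R^d)$ satisfy $\min\zeta_0>-1$, and let $\phi=\sigma\mathcal H(\zeta_0)-\fg\zeta_0$. There exist $\varepsilon,C>0$ with the following property. Suppose that $\alpha\in[0,1]$, $0<|\gamma|\le\Gamma$ and
\begin{equation}\label{small}
\cE_0:=|\gamma|\norm{\zeta_0}_{H^N}+\norm\ff_N+\norm\cT_N\le\varepsilon|\gamma|^{1/2},
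\end{equation}
and take $u_0=-\gamma E\p_1\zeta_0$. Then the following hold.
\begin{enumerate}
\item There is a unique solution $X_*\in\bX_\st$ of \eqref{flat} with $\norm{X_*}_{\bX_\st}\le C^{-1}|\gamma|^{1/2}$. It satisfies $\norm{X_*}_{\bX_\st}+|\gamma|^{1/2}\norm{\eta_*}_{L^\infty}\le C\cE_0$.
\item $X_*$ is asymptotically stable, with radius $\varepsilon|\gamma|^{1/2}$ and constant $C$.
\end{enumerate}
\end{thm}

The choice $\zeta_0=0$ gives small waves of any nonzero speed. By uniqueness, for data small in a high enough norm these are the waves of \cite{LT}, and of \cite{KT} for the linear slip law. The choice $\ff=0$, $\cT=0$ makes \eqref{small} hold for all small $\gamma$, however large $\zeta_0$ is. This gives stable solitary waves within $O(|\gamma|^{1/2})$ of any prescribed smooth profile. Perturbing from a large static profile is the idea of \cite{BrN,BN}. We do not treat $\sigma=0$, $\gamma=0$, or waves whose only eigenvalues are purely imaginary, and we prove no rate of decay.

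We now describe the proof. At low frequencies a perturbation behaves like a solution of
\[
D_t\eta-\Delta\eta=\diverge(\mathsf c\,\eta),
\]
where $\mathsf c$ is a localized coefficient produced by the wave. Dissipation controls $\nabla\eta$ in $L^2_{t,x}$, but for $d=1,2$ this does not control $\mathsf c\,\eta$.

Our remedy comes from \cite{KT}. There the slip condition is built into a parameter-dependent family of spaces. Estimates uniform in the parameter follow from the sign of the friction and from tangential differentiation. The surface is recovered by testing against solenoidal extensions, in the anisotropic space of \cite{LT}, whose symbol has size $|\gamma\xi_1|+|\xi|^2$. We carry out this scheme with the spectral parameter $\lambda$ as a second parameter. The symbol becomes $|\Im\lambda-\gamma\xi_1|+|\xi|^2$, and the resulting spaces embed into $L^\infty$ uniformly in $\lambda$, with constant $|\gamma|^{-1/2}$. In the time domain this bounds the low frequencies of $\eta$ in $L^\infty_xL^2_t$, which is exactly what the term $\mathsf c\,\eta$ requires.

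Several other ingredients are borrowed. The $L^\infty_xL^2_t$ bound is a dissipative relative of local smoothing \cite{KPV}, and transversality was used in this way for viscous shocks by Goodman \cite{Go}. Our $\lambda$-dependent norms go back to Kaplan \cite{Kap}, and the variable $z$ of Section \ref{sec:wave} is a solenoidal version of Alinhac's good unknown \cite{Al}. Theorem \ref{thm:wave} is proved by a contradiction argument of limiting absorption type, and the instability by the Lyapunov-Perron method.

\subsection{Notational conventions and outline of the article}

Hats denote the horizontal Fourier transform, and $(\cdot,\cdot)$ is the $L^2$ inner product. We write $\eta=\eta_\lo+\eta_\hi$, using a smooth frequency cutoff that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Implicit constants depend on $n,s,\fg,\sigma,\zeta_0$, the cutoffs, and an upper bound for $|\gamma|$. Only in statements involving the linearization $\Upsilon$ about a wave may they also depend on that wave, its data, $\gamma$ and $\alpha$.

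Section \ref{sec:princ} treats the principal part of the resolvent problem, and Section \ref{sec:wave} the full linearization. Section \ref{sec:evol} passes to the time domain. Section \ref{sec:nonlin} contains the nonlinear analysis. Elementary tools are collected in the appendix.

\section{The resolvent problem for the principal part}\label{sec:princ}

\subsection{Preliminaries}

Throughout, $\Re\lambda\ge0$ and $D_\lambda=\lambda-\gamma\p_1$, and spaces are complexified when $\lambda$ appears. Let $\norm w_\lambda^2=\norm w_V^2+|\lambda|\norm w_{L^2}^2$, and let $V_\lambda^*$ be the antidual of $V$ with the dual norm $\norm\cdot_*$. Define
\[
\cX_\lambda=\{(w,\eta):w\in V,\ \hat\eta\in L^1_{\mathrm{loc}},\ \nabla\eta\in H^{1/2},\ D_\lambda\eta=w_n\text{ on }\Sigma_1\},\qquad\norm X_\lambda=\norm w_\lambda+\norm{\nabla\eta}_{H^{1/2}} .
\]

\begin{lem}\label{lem:low}
For $X\in\cX_\lambda$ we have
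\[
\norm{\hat\eta}_{L^1(B(0,2))}\lesssim|\gamma|^{-1/2}\norm X_\lambda\quad\text{and}\quad|\lambda|\norm\eta_{H^{1/2}}\lesssim\norm X_\lambda .
\]
In particular, $\cX_\lambda$ is complete.
\end{lem}

\begin{proof}
Let $\tau=\Im\lambda$. By \eqref{trace},
\[
\frac{(\tau-\gamma\xi_1)^2+|\xi|^4}{|\xi|^2}|\hat\eta(\xi)|^2\le\norm{\hat w(\xi,\cdot)}_{L^2}^2+|\xi|^2|\hat\eta(\xi)|^2 .
\]
The first bound follows from the Cauchy-Schwarz inequality and Lemma \ref{lem:int}. The second follows from $\lambda\eta=w_n+\gamma\p_1\eta$.
\end{proof}

The matrices $m=J_0M_0^TM_0$ and $B=D\mathsf n(\nabla\zeta_0)$ are symmetric and uniformly positive, and all their derivatives are bounded. Define the sesquilinear forms
\[
a(w,\psi)=(\Theta_0[w],\nabla(M_0\psi))+\alpha^{-1}(w,\psi)_{\Sigma_0},\qquad c(\eta,\psi)=\fg(\nabla\eta,\psi')_\Omega+\sigma\langle B\nabla\eta,\nabla\psi_n\rangle_{\Sigma_1} .
\]
Then $|c(\eta,\psi)|\lesssim\norm{\nabla\eta}_{H^{1/2}}\norm\psi_{H^1}$, and
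\begin{equation}\label{korn}
a(w,w)\asymp\norm w_V^2 .
\end{equation}
Indeed, the first term of $a(w,w)$ equals $\frac12\int_{\Omega_{\zeta_0}}|\mathbb Dv|^2$ for $v=(M_0w)\circ\fF^{-1}$. Cut $\Omega_{\zeta_0}$ into the uniformly Lipschitz cells that lie over unit cubes. On each cell, Korn's inequality \cite{Ni} controls $v$ up to a rigid motion, and the trace on $\Sigma_0$ controls that motion. Since $\alpha^{-1}\ge1$, the constants do not depend on $\alpha$.

The principal part of the linearization is
\[
\langle\cL(w,\eta),\psi\rangle=(mD_tw,\psi)+a(w,\psi)+c(\eta,\psi),
\]
and $\cL_\lambda$ is obtained by replacing $D_t$ with $D_\lambda$. Let $\cL^\flat$ be the operator with $\zeta_0=0$, and let $\cL^\theta=(1-\theta)\cL^\flat+\theta\cL$ for $\theta\in[0,1]$. The coefficients of $\cL^\theta$ have all the properties just listed.

\subsection{Energy estimates and the associated isomorphism}

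For a real field $b\in H^\infty(\Omega;\R^d)$ define
\begin{equation}\label{Q}
\cQ\eta=\big(-\p_n(b\bar\eta),\ \diverge'(b\bar\eta)\big).
\end{equation}
This field is solenoidal and vanishes near $\Sigma_0$. By Lemma \ref{lem:low} it belongs to $V$ whenever $X\in\cX_\lambda$.

\begin{lem}\label{lem:energy}
Let $X\in\cX_\lambda$, $z=w+\cQ\eta$ and $F=\cL_\lambda(z,\eta)$. There is $\psi_\eta\in V$, the image of $\nabla\eta\in H^{1/2}$ under a fixed bounded linear map, such that $\norm{\psi_\eta}_\lambda\lesssim\norm X_\lambda$ and
\begin{align}
\norm z_V^2&\lesssim|\langle F,z\rangle|+\mathcal J,\label{en1}\\
|\lambda|\norm z_{L^2}^2+\norm{\nabla\eta}_{H^{1/2}}^2&\lesssim|\langle F,z\rangle|+|\langle F,\psi_\eta\rangle|+\norm z_V\big(\norm z_V+\norm X_\lambda\big),\label{en2}
\end{align}
where
\[
\mathcal J=\int_\Omega|\gamma\p_1m||z|^2+\int_{\Sigma_1}|\gamma\p_1B||\nabla\eta|^2+\sum_{j\le2}\int_{\Sigma_1}|\nabla^jb|(|\eta|+|\nabla\eta|)|\nabla\eta| .
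\]
The same holds for $\cL^\theta_\lambda$, uniformly in $\theta$.
\end{lem}

\begin{proof}
We first take the real part of $\langle F,z\rangle$. Integration by parts gives $\Re(mD_\lambda z,z)\ge\frac\gamma2(\p_1m\,z,z)$. Next split $c(\eta,z)=c(\eta,w)+c(\eta,\cQ\eta)$.

Since $\diverge'\int_0^1w'\,dx_n=-D_\lambda\eta$, the gravitational part of $c(\eta,w)$ is a positive multiple of $\int(\Re\lambda-i\Im\lambda+i\gamma\xi_1)|\hat\eta|^2$, whose real part is nonnegative. The capillary part has real part at least $\frac{\sigma\gamma}2(\p_1B\nabla\eta,\nabla\eta)$. Further,
\[
c(\eta,\cQ\eta)=-\fg(\nabla\eta,b\eta)_{\Sigma_1}+\sigma\langle B\nabla\eta,\nabla\diverge(b\eta)\rangle_{\Sigma_1} .
\]
The only term here with two derivatives on $\eta$ satisfies
\[
\Re\langle B\nabla\eta,(b\cdot\nabla)\nabla\eta\rangle=-\tfrac12(\p_j(b_jB)\nabla\eta,\nabla\eta).
\]
These integrations by parts are justified by the density of smooth functions in $H^{1/2}$. With \eqref{korn} we obtain \eqref{en1}. Solving the identity for $\langle F,z\rangle$ for the term $\lambda(mz,z)$ gives the bound on $|\lambda|\norm z_{L^2}^2$ in \eqref{en2}.

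To estimate the surface, let $\mathcal C=\fg-\sigma\diverge(B\nabla\cdot)$ and $\kappa=\mathcal C\eta$. The elliptic operator $\mathcal C$ is an isomorphism from $H^{3/2}$ to $H^{-1/2}$. The function $\eta-\kappa_\lo/\fg=\eta_\hi+\frac\sigma\fg(\diverge(B\nabla\eta))_\lo$ lies in $H^{3/2}$, and
\[
\mathcal C(\eta-\kappa_\lo/\fg)=\kappa_\hi+\tfrac\sigma\fg\diverge(B\nabla\kappa_\lo).
\]
Therefore $\norm{\nabla\eta}_{H^{1/2}}\lesssim\norm{\nabla\kappa}_{H^{-3/2}}$.

Set $\psi_\eta=-E\Lambda^{-3}\Delta\kappa$, so that $c(\eta,\psi_\eta)=\norm{\nabla\kappa}_{H^{-3/2}}^2$. By \eqref{extest} and Lemma \ref{lem:low},
\[
\norm{\psi_\eta}_{H^1}\lesssim\norm{\nabla\eta}_{H^{1/2}},\qquad|\lambda|\norm{\psi_\eta}_{L^2}\lesssim|\lambda|\norm{\nabla\eta}_{H^{-1/2}}\lesssim\norm X_\lambda .
\]
Since $\psi_\eta$ vanishes near $\Sigma_0$, it follows that $\norm{\psi_\eta}_\lambda\lesssim\norm X_\lambda$ and
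\[
|(mD_\lambda z,\psi_\eta)|+|a(z,\psi_\eta)|\lesssim\norm z_V\norm X_\lambda .
\]
Testing $F$ with $\psi_\eta$ now completes the proof of \eqref{en2}.
\end{proof}

\begin{thm}\label{thm:princ}
There is $\varepsilon_0>0$ such that if
\begin{equation}\label{slow}
\norm{\gamma\p_1m}_{L^\infty}+\norm{\gamma\p_1B}_{L^\infty}\le\varepsilon_0,
\end{equation}
then $\cL_\lambda:\cX_\lambda\to V_\lambda^*$ is an isomorphism, and the norm of its inverse is bounded independently of $\lambda$, $\alpha$ and $\gamma$. In particular, this always holds for $\cL^\flat_\lambda$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:energy} to $\cL_\lambda^\theta$ with $b=0$. From \eqref{en2} and Young's inequality, $\norm X_\lambda^2\lesssim\norm F_*^2+\norm w_V^2$. From \eqref{en1}, $\norm w_V^2\lesssim\norm F_*\norm X_\lambda+\varepsilon_0\norm X_\lambda^2$. For small $\varepsilon_0$ this yields $\norm X_\lambda\lesssim\norm{\cL^\theta_\lambda X}_*$.

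By the method of continuity, it remains to show that $\cL^\flat_\lambda$ has dense range. Let $\Pi_R$ be the Fourier projection onto $\{|\xi|\le R,\ |\lambda-i\gamma\xi_1|\ge1/R\}$. It commutes with $\cL^\flat_\lambda$. On $\Pi_RV$ the form $\langle\cL^\flat_\lambda(w,D_\lambda^{-1}w_n),\psi\rangle$ is bounded, and it is coercive by the proof of \eqref{en1}. The Lax-Milgram theorem puts $\Pi_RF$ in the range for every $F\in V_\lambda^*$. Finally, $\Pi_RF\to F$ as $R\to\infty$, because $\gamma\neq0$.
\end{proof}

\section{Linear analysis about a solitary wave}\label{sec:wave}

In this section the reference is a smooth solitary wave and $\Upsilon$ is the linearization of $\Xi$ at $0$. We use \eqref{Q} with $b=u_0'/J_0$. The difference $\Upsilon-\cL$ contains terms of top order, which the next lemma isolates.

\begin{lem}\label{lem:struct}
We have $\Upsilon X=\cL(w+\cQ\eta,\eta)+\cP X$, where $\langle\cP X,\psi\rangle=(f,\psi)_\Omega+(k,\psi)_{\Sigma_1}$. Here $f$ is a linear combination of $w$, $\nabla w$, $\bar\eta$, $\nabla\bar\eta$, $\nabla^2\bar\eta$ and $D_t\bar\eta=\overline{w_n}$, and $k$ is a linear combination of the traces of $\bar\eta$ and $\nabla\bar\eta$. All coefficients belong to $H^\infty$.
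\end{lem}

\begin{proof}
In components, $Mu=(u'/J,\ u_n+\nabla'\Phi\cdot u'/J)$. With $z=w+\cQ\eta$, its first variation is therefore
\[
M_0w+M_0(-b\,\p_n\bar\eta,\ b\cdot\nabla'\bar\eta)=M_0z+\bar\eta\,M_0(\p_nb,-\diverge'b).
\]
Insert this into \eqref{Xi}. The term $JM^TD_t(Mu)$ contributes $mD_tz$ and terms of the stated form. The transport and forcing terms contribute only terms of the stated form.

The variation of $\Theta$ is $\Theta_0[z]$ plus a combination of $\bar\eta$ and $\nabla\bar\eta$. This combination vanishes near $\Sigma_0$, as does the variation of $M$ in the test field $M\psi$. Integrating these two contributions by parts produces terms of the stated form. The friction, gravity and curvature terms complete $a(z,\psi)+c(\eta,\psi)$. Every coefficient in $\cP$ contains as a factor one of $u_0$, $\p_1\zeta_0$, $\ff\circ\fF$, $\cT\circ\fF$, or a derivative of these, and so lies in $H^\infty$.
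\end{proof}

By Lemma \ref{lem:low}, the operators
\[
\Upsilon^\theta_\lambda X=\cL^\theta_\lambda(w+\theta\cQ\eta,\eta)+\theta\cP X
\]
are bounded from $\cX_\lambda$ to $V_\lambda^*$, uniformly in $\lambda$. They join $\cL^\flat_\lambda$ to $\Upsilon_\lambda=\Upsilon^1_\lambda$. The eigenvalues are the $\lambda$ for which $\Upsilon_\lambda$ is not injective.

We call a bounded family in $L^2$ \emph{tight} if its norm on $\{|x'|>R\}$ tends to zero uniformly as $R\to\infty$. Multiplication by an $H^\infty$ function makes a bounded family in $L^2+L^\infty$ tight. Multiplication by a bounded function vanishing at infinity makes a bounded family in $L^2$ tight.

\begin{lem}\label{lem:compact}
Fix $\theta\in[0,1]$. Suppose that $\norm{X_j}_{\lambda_j}\le1$, that $\norm{\Upsilon^\theta_{\lambda_j}X_j}_*\to0$, and that $X_j\to0$ in distributions. Then $\norm{X_j}_{\lambda_j}\to0$.
\end{lem}

\begin{proof}
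By Lemma \ref{lem:low}, $\eta_j$ is bounded in $H^{3/2}+C_b^k$ for every $k$, and $z_j=w_j+\theta\cQ\eta_j$ is bounded in $\norm\cdot_{\lambda_j}$. Both $z_j$ and $\psi_{\eta_j}$ tend to zero weakly in $H^1$. By Rellich's theorem they tend to zero locally in $L^2(\Omega)$ and $L^2(\Sigma_1)$, and $\eta_j\to0$ in $H^1_{\mathrm{loc}}$.

The functions $f_j,k_j$ that represent $\cP X_j$ are tight, so $\langle\cP X_j,z_j\rangle$ and $\langle\cP X_j,\psi_{\eta_j}\rangle$ tend to zero. Tightness also gives $\mathcal J_j\to0$. Hence \eqref{en1} yields $\norm{z_j}_V\to0$, and then \eqref{en2} yields
\[
\norm{z_j}_{\lambda_j}+\norm{\nabla\eta_j}_{H^{1/2}}\to0 .
\]
The extension of $(\eta_j)_\lo$ and its derivatives are bounded and tend to zero locally uniformly. Since $b\in H^\infty$, we conclude that $\norm{\cQ\eta_j}_{H^1}\to0$. Also $|\lambda_j|\norm{\cQ\eta_j}_{L^2}\lesssim1$ by Lemma \ref{lem:low}. Thus $\norm{\cQ\eta_j}_{\lambda_j}\to0$, and the claim follows.
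\end{proof}

\begin{thm}\label{thm:wave}
The following hold.
\begin{enumerate}
\item The set of eigenvalues is bounded.
\item If $\omega\ge0$ and no eigenvalue has $\Re\lambda\ge\omega$, then $\Upsilon_\lambda:\cX_\lambda\to V^*_\lambda$ is an isomorphism for $\Re\lambda\ge\omega$, with uniformly bounded inverse.
\end{enumerate}
\end{thm}

\begin{proof}
For fixed $\lambda$, Lemma \ref{lem:compact} shows that each $\Upsilon^\theta_\lambda$ has closed range and finite dimensional kernel. The index of a continuous family of such operators is constant \cite[Chapter IV]{Ka}. By Theorem \ref{thm:princ}, $\Upsilon_\lambda$ therefore has index zero.

Now suppose that $\norm{X_j}_{\lambda_j}=1$ and $\norm{\Upsilon_{\lambda_j}X_j}_*\to0$. If $|\lambda_j|\to\infty$, then $w_j$ and $\eta_j$ tend to zero in $L^2$, which contradicts Lemma \ref{lem:compact}. This proves the first item. For the second it remains to exclude the case $\lambda_j\to\lambda$ with $\Re\lambda\ge\omega$.

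The danger is that $\hat\eta_j$ concentrates at $\xi=0$ and leaves a constant in the limit. When $d=1$, Lemma \ref{lem:low} alone does not prevent this. Let $P_\delta$ be the Fourier projection onto $\{|\xi|\le\delta\}$, with $\delta\le1$. It commutes with $\cL^\flat_{\lambda_j}$, so Theorem \ref{thm:princ} gives
\[
\norm{P_\delta X_j}_{\lambda_j}\lesssim\norm{\Upsilon_{\lambda_j}X_j}_*+\norm{P_\delta(\Upsilon_{\lambda_j}-\cL^\flat_{\lambda_j})X_j}_* .
\]
In the last functional the friction cancels, and the coefficients of $\cL-\cL^\flat$ vanish at infinity. Since $\lambda_j$ is bounded, $(\Upsilon_{\lambda_j}-\cL^\flat_{\lambda_j})X_j$ is a sum of pairings of $\psi$, $\nabla\psi$, $\psi|_{\Sigma_1}$ and $\nabla'\psi_n|_{\Sigma_1}$ with tight sequences $g_j$. By Bernstein's inequality,
\[
\norm{P_\delta g_j}_{L^2}\lesssim(\delta R)^{d/2}\norm{g_j}_{L^2}+\norm{g_j}_{L^2(|x'|>R)} .
\]
Applying Lemma \ref{lem:low} to $P_\delta X_j$, we find that
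\[
\lim_{\delta\to0}\limsup_{j\to\infty}\norm{\hat\eta_j}_{L^1(B(0,\delta))}=0 .
\]
Along a subsequence, $w_j$ converges weakly in $V$ and $\hat\eta_j$ converges weakly in $L^2$ away from the origin. By the last display and Lemma \ref{lem:low}, $X_j$ then converges in distributions to some $X\in\cX_\lambda$. Passing to the limit against a fixed $\psi$ gives $\Upsilon_\lambda X=0$, so $X=0$. This again contradicts Lemma \ref{lem:compact}. Thus $\Upsilon_\lambda$ is uniformly bounded below, and having index zero it is invertible.
\end{proof}

\section{The linear evolution problem}\label{sec:evol}

In this section $\cM$ denotes either $\cL$, under the hypothesis \eqref{slow}, or $\Upsilon$, under the hypothesis that no eigenvalue has $\Re\lambda\ge0$. We identify a pair $(f,k)$ with the functional $\psi\mapsto(f,\psi)_\Omega+(k,\psi)_{\Sigma_1}$.

\subsection{Regularity for the resolvent problem}

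\begin{prop}\label{prop:reg}
Let $\Re\lambda\ge0$, $f\in H^{s,0}$, $k\in H^{s+1/2}$ and $X=\cM_\lambda^{-1}(f,k)$. Then $\alpha\p_nw'=w'$ on $\Sigma_0$, and
\begin{equation}\label{res}
\norm w_{H^{s,2}}+|\lambda|\norm w_{H^{s,0}}+\norm{\nabla\eta}_{H^{s+3/2}}\lesssim\norm f_{H^{s,0}}+\norm k_{H^{s+1/2}}+|\lambda|^{1/4}\norm k_{H^s} .
\end{equation}
The same holds for $\Upsilon_\lambda$ on any half-plane $\Re\lambda\ge\omega\ge0$ that contains no eigenvalue.
\end{prop}

\begin{proof}
Horizontal translations $T_y$ act isometrically on $\cX_\lambda$ and $V^*_\lambda$. The operator $T_y\cM_\lambda T_{-y}$ is $\cM_\lambda$ with translated coefficients, and its friction term does not depend on $y$. It is therefore smooth in $y$ in operator norm, uniformly in $\lambda$ and $\alpha$, and so is its inverse. Write $F=(f,k)$ and differentiate $T_yX=(T_y\cM_\lambda^{-1}T_{-y})T_yF$. For horizontal multi-indices $\beta$ this gives
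\[
\sum_{|\beta|\le j}\norm{\p^\beta X}_\lambda\lesssim\sum_{|\beta|\le j}\norm{\p^\beta F}_* .
\]
We use this with $j=s+1$, and also with $j=s$ after multiplying by $|\lambda|^{1/2}$. Since
\[
|\lambda|^{1/2}\norm\psi_{L^2}+|\lambda|^{1/4}\norm\psi_{L^2(\Sigma_1)}\lesssim\norm\psi_\lambda,
\]
we obtain \eqref{res} with $H^{s+1,1}$ in place of $H^{s,2}$.

For the second vertical derivative, test with compactly supported $\psi$. By de Rham's theorem there is $p$ with
\[
-\p_i(\mathsf a^{ij}\p_jw)+\nabla p=\tilde f .
\]
Here the $\mathsf a^{ij}$ are the principal coefficient matrices of $a$, and $\tilde f$ is bounded in $H^{s,0}$ by quantities already estimated. Thus $\p^\beta\nabla p\in H^{-1}(\Omega)$ for $|\beta|\le s+1$. Ne\v cas's inequality $\norm r_{L^2}\lesssim\norm r_{H^{-1}}+\norm{\nabla r}_{H^{-1}}$ (see \cite[Chapter IV]{BF}), applied on unit cubes, then bounds $\nabla'p$ in $H^{s,0}$.

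Next, $\p_n^2w_n=-\diverge'\p_nw'$. The quadratic form of $\mathsf a^{nn}$ is $y\mapsto\frac{J_0}2|M_0y\otimes\nu+\nu\otimes M_0y|^2$, where $\nu$ is the last column of $\mathcal A$ at $\eta=0$. It is uniformly positive. The horizontal components of the equation therefore bound $\p_n^2w'$ in $H^{s,0}$, and the vertical component bounds $\p_np$. No boundary condition was used in this step, so it is uniform in $\alpha$. For $\alpha>0$, the slip condition follows by integrating by parts against $\psi\in V$ supported near $\Sigma_0$.
\end{proof}

\subsection{Space-time spaces and multipliers}

For $j=0,1,2$, let $\bE^j_\dec$ be the space of restrictions to $(0,\infty)\times\Omega$ of functions whose full space-time Fourier transform is square integrable after multiplication by $\langle\xi\rangle^s(1+|\tau|+|\xi|^2+\xi_n^2)^{j/2}$. Thus $\bE_\dec^0=L^2_tH^{s,0}$ and $\bE^2_\dec=L^2_tH^{s,2}\cap H^1_tH^{s,0}$. We adjoin the time-independent functions by setting
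\[
\bE^j=H^{s,j}\oplus\bE^j_\dec,\qquad\mathbb K=H^{s+1/2}\oplus\big(L^2_tH^{s+1/2}\cap H^{1/4}_tH^s\big),\qquad\bX=\bX_\st\oplus\bX_\dec,\qquad\bY=\bE^0\times\mathbb K .
\]
We write $\bY=\bY_\st\oplus\bY_\dec$ accordingly. We use the following standard facts \cite{LM}.
\begin{enumerate}
\item $\bE^1=[\bE^0,\bE^2]_{1/2}$.
\item The maps $\nabla:\bE^{j+1}\to\bE^j$ and $\p_t:\bE^2\to\bE^0$, and the trace $\bE^1\to\mathbb K$, are bounded.
\item $\bE^2_\dec\hookrightarrow C_0([0,\infty);H^{s,1})$.
\item Extension by zero is bounded on $H^{1/4}_t$.
\end{enumerate}

Let $\bA$ be the Banach algebra of functions that act boundedly by multiplication on both $\bE^0$ and $\bE^2$, with the larger of the two operator norms. Its elements also act on $\bE^1$, by interpolation. Considering powers shows that $\bA\hookrightarrow L^\infty$.

\begin{lem}\label{lem:mult}
The spaces $C^{s+2}_b(\Omega)$ and $\bE^2$ embed in $\bA$. For $X\in\bX$,
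\[
\norm{\bar\eta}_\bA+\norm{\nabla\bar\eta}_\bA\lesssim|\gamma|^{-1/2}\norm X_\bX,\qquad\norm{\nabla'\bar\eta}_{\bE^2}+\norm{D_t\bar\eta}_{\bE^2}\lesssim\norm X_\bX .
\]
\end{lem}

\begin{proof}
The claim for $C_b^{s+2}$ is Leibniz's rule. Since $H^s(\R^d)$ is an algebra and $H^{s,1}\hookrightarrow L^\infty_{x_n}H^s$, we have $\norm{yy'}_{H^{s,0}}\lesssim\norm y_{H^{s,1}}\norm{y'}_{H^{s,0}}$. An element $y\in\bE^2$ lies in $L^\infty_tH^{s,1}$, and its decaying part lies in $L^2_tH^{s,2}$. Hence $y\cdot\bE^0\subset\bE^0$, and $\nabla y\nabla y'\in\bE^0$ for $y'\in\bE^2$. Leibniz's rule now gives $\bE^2\hookrightarrow\bA$.

By \eqref{extest}, \eqref{trace} and $\p_t\eta=w_n+\gamma\p_1\eta$, the functions $\nabla'\bar\eta$, $D_t\bar\eta=\overline{w_n}$, $\overline{\eta_\hi}$ and $\nabla\overline{\eta_\hi}$ are bounded in $\bE^2$ by $\norm X_\bX$. It remains to treat $\overline{\eta_\lo}$ and its gradient. For $X\in\bX_\st$ they are bounded in $C_b^{s+2}$ by Lemma \ref{lem:low} with $\lambda=0$.

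Let $X\in\bX_\dec$, and let $y$ be any fixed spatial derivative of $\overline{\eta_\lo}$. By Bernstein's inequality, $y\in L^\infty_{t,x}$ and $\p_ty\in L^2_tL^\infty_x$, with norms at most $C\norm X_\bX$. We claim that
\begin{equation}\label{smoothing}
\sup_{x\in\Omega}\norm{y(\cdot,x)}_{L^2_t}\lesssim|\gamma|^{-1/2}\norm X_\bX .
\end{equation}
Extend $\eta$ to $t<0$ by $e^{\gamma t\p_1+|t|\Delta}\eta(0)$. On the whole time axis we then have $\nabla\eta\in L^2_{t,x}$ and $|D|^{-1}D_t\eta\in L^2_{t,x}$, with norms at most $C\norm X_\bX$. Let $\tilde\eta(\tau,\xi)$ be the space-time Fourier transform. Applying Lemma \ref{lem:int} for each $\tau$, as in Lemma \ref{lem:low}, gives
\[
\int_\R\norm{\tilde\eta(\tau,\cdot)}^2_{L^1(B(0,2))}\,d\tau\lesssim|\gamma|^{-1}\norm X^2_\bX .
\]
Plancherel's theorem in $t$ proves \eqref{smoothing}, after removing the frequencies $|\xi|<\delta$ and letting $\delta\to0$.

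By \eqref{smoothing}, multiplication by $y$ maps $H^{s,j}$ into $L^2_tH^{s,j}$. The bounds on $y$ and $\p_ty$ control all remaining terms in Leibniz's rule.
\end{proof}

\subsection{Initial data and the solution operator}

\begin{lem}\label{lem:lift}
We have $\bX_\dec\hookrightarrow C_0([0,\infty);\cD)$, and the map $X\mapsto X(0)$ has a bounded linear right inverse. Both bounds are uniform in $\alpha$.
\end{lem}

\begin{proof}
Let $\mathcal K=|D|^2\Lambda^{-1}$. For $X\in\bX_\dec$, \eqref{trace} shows that $(D_t+\mathcal K)\eta\in L^2_tY^{s+3/2}$, so $\eta(t)\to0$ in $H^{s+2}$ by Lemma \ref{lem:heat}. Only the friction part of the norm remains. With $y=\Lambda^sw'$, the slip condition gives
\[
\frac d{dt}\Big(\int_\Omega(1-x_n)|\p_ny|^2+\frac1\alpha\int_{\Sigma_0}|y|^2\Big)=-2\int_\Omega\p_n\big((1-x_n)\p_ny\big)\cdot\p_ty .
\]
Since $\alpha^{-1}|y|^2=\alpha|\p_ny|^2$ on $\Sigma_0$, the differentiated quantity and its derivative are both integrable in time. This proves the embedding.

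Let $A$ be the positive self-adjoint operator associated with the form $a$ for $\zeta_0=0$, on the $L^2$ closure of $V$. It commutes with $\Lambda$. By the argument of Proposition \ref{prop:reg}, elements of its domain obey the slip condition and satisfy $\norm w_{H^2}\lesssim\norm{Aw}_{L^2}$ uniformly in $\alpha$; compare \cite[Section 2]{KT}. Given $X^\ini\in\cD$, the spectral theorem therefore bounds $\tilde w=e^{-tA}w^\ini$ in $\bE^2_\dec$. Let $\eta$ solve
\[
D_t\eta=\tilde w_n+\chi,\qquad\chi=\mathcal K\big(e^{-t\Lambda^2}\eta^\ini-\eta\big),\qquad\eta(0)=\eta^\ini .
\]
Lemma \ref{lem:heat} bounds $\eta$, and the equation then bounds $\chi$ in $L^2_tY^{s+3/2}\cap H^1_tY^{s-1/2}$. Since $\chi(0)=0$, the pair $(\tilde w+E\chi,\eta)$ is the required element of $\bX_\dec$.
\end{proof}

By Lemma \ref{lem:lift}, forward time shifts of an element of $\bX$ converge to its time-independent part, and the same is true in $\bY$. Hence any continuous map from a ball of $\bX$ to $\bY$ that commutes with shifts also commutes with taking time-independent parts. We call this the \emph{shift principle}.

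\begin{thm}\label{thm:evol}
For $F\in\bY_\dec$ and $X^\ini\in\cD$ there is a unique $X=\mathcal S(F,X^\ini)\in\bX_\dec$ with $\cM X=F$ and $X(0)=X^\ini$. It satisfies
\[
\norm X_\bX\lesssim\norm F_\bY+\norm{X^\ini}_\cD .
\]
If $X^\ini=0$ and the functional $F$ vanishes on $[0,T]$, then so does $X$.
\end{thm}

\begin{proof}
Integration by parts, the slip condition, and Lemmas \ref{lem:struct} and \ref{lem:mult} show that $\cM$ maps $\bX_\dec$ boundedly to $\bY_\dec$. By Lemma \ref{lem:lift} we may thus assume $X^\ini=0$. Extend $F$ by zero to $t<0$ and take its Laplace transform. The right side of \eqref{res} is then square integrable on the lines $\Re\lambda=\omega$, uniformly in $\omega>0$.

For $\Re\lambda>0$, the map $\iota_\lambda(w,\eta)=(w+(\lambda-1)E\eta,\eta)$ is an isomorphism from $\cX_1$ to $\cX_\lambda$, and $\cM_\lambda\iota_\lambda$ is a polynomial in $\lambda$. The solution of the resolvent problem is therefore holomorphic in $\lambda$. By \eqref{res} and the Paley-Wiener theorem, it is the Laplace transform of a solution with $X(0)=0$, $w\in\bE^2_\dec$ and $\nabla\eta\in L^2_tH^{s+3/2}$. Lemma \ref{lem:heat} bounds $\eta$ in $C_0([0,\infty);H^{s+2})$.

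Uniqueness follows from the injectivity of $\cM_\lambda$. For the last claim, solve from time $T$ with zero data, extend by zero, and use uniqueness.
\end{proof}

\section{Nonlinear analysis}\label{sec:nonlin}

\subsection{Preliminaries}

Integrating by parts in \eqref{Xi} and using the slip condition for $u_0$, we find that
\begin{equation}\label{split}
\langle\Xi(X),\psi\rangle=\langle\cL X+\cR(X),\psi\rangle+\fg\int_\Omega\nabla\zeta_0\cdot\psi'+\int_{\Sigma_1}(\phi-\sigma\mathcal H(\zeta_0))\psi_n,
\end{equation}
where $\cR=(f,k)$ is given by
\begin{align*}
f&=(JM^TM-m)D_tw+JM^TMD_tu_0+M^T\big[J(D_tM)u+(u-D_t\Phi\,e_n)\cdot\nabla(Mu)\big]\\
&\quad-M^T\diverge\Theta+M_0^T\diverge\Theta_0[w]-JM^T\ff\circ\fF,\\
k&=M^T\Theta e_n-M_0^T\Theta_0[w]e_n-\sigma\diverge'R(\nabla'\bar\eta)\,e_n+M^T(\cT\circ\fF)(-\nabla'\Phi,1).
\end{align*}
Here $R(y)=\mathsf n(\nabla\zeta_0+y)-\mathsf n(\nabla\zeta_0)-By$. No term on $\Sigma_0$ appears, because $\fF$ is the identity there. Set
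\[
\cE=\norm{u_0}_{H^{s,2}}+|\gamma|\norm{\p_1\zeta_0}_{H^{s+2}}+\norm\ff_N+\norm\cT_N .
\]

\begin{thm}\label{thm:nonlin}
There is $r_0>0$ such that $\cR$ is a $C^2$ map from $\{\norm X_\bX<r_0|\gamma|^{1/2}\}$ to $\bY$, with bounded second derivative, and
\[
\norm{\cR(0)}_\bY\lesssim\cE,\qquad\norm{D\cR(X)}\lesssim|\gamma|^{-1/2}(\norm X_\bX+\cE).
\]
The implicit constants may also depend on an upper bound for $\cE$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:mult}, $\bar\eta$ and $\nabla\bar\eta$ are $O(r_0)$ in $\bA$. For small $r_0$ the map $\fF$ is thus a diffeomorphism. Geometric and binomial series show that $J^{\pm1}$, $M$, $\mathcal A$, and the derivative of $M$ with respect to $\nabla\Phi$ are analytic $\bA$-valued functions of $\nabla\bar\eta$. They also show that $R(y)$ is a sum of products $y_iy_j$ with analytic $\bA$-valued coefficients. The first $X$-derivative of each of these coefficients is $O(|\gamma|^{-1/2})$.

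The same lemma bounds $u$ and $D_t\Phi=\overline{w_n}-\gamma\varphi\p_1\zeta_0$ in $\bE^2$ by $C(\norm X_\bX+\cE)$. The bracket in $f$ is bilinear in $(u,D_t\Phi)$, with values in $\bE^0$. The term $(JM^TM-m)D_tw$ has a coefficient that vanishes at $\eta=0$, and the term with $D_tu_0$ is linear in $u_0$.

The viscous terms have the form $(\mathcal B(\eta)-\mathcal B(0))w+\mathcal B(\eta)u_0$, where $\mathcal B(\eta)u=(-M^T\diverge\Theta,M^T\Theta e_n)$. Since $Mu\in\bE^2$ and $\Theta\in\bE^1$, the operator $\mathcal B(\eta):\bE^2\to\bY$ is analytic in $\nabla\bar\eta\in\bA$. Finally, $R(\nabla'\bar\eta)\in\bE^2$ is quadratic, so the trace of its divergence lies in $\mathbb K$. All of these terms obey the stated bounds.

It remains to treat the compositions. We claim that for real $\mu$,
\begin{equation}\label{exp}
\norm{e^{i\mu\bar\eta}}_\bA\lesssim\langle\mu\rangle^{s+3} .
\end{equation}
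For fixed $(t,x_n)$, $\nabla'\bar\eta$ is bounded in $H^s$ and so multiplies $H^j$ for $j\le s$. By induction on $j$, multiplication by $e^{i\mu\bar\eta}$ has norm $O(\langle\mu\rangle^s)$ on $H^s(\R^d)$, and hence on $\bE^0_\dec$. Write $\bar\eta=y_\st+y_\dec$. For $G\in H^{s,0}$,
\[
e^{i\mu\bar\eta}G=e^{i\mu y_\st}G+i\mu\int_0^1e^{i\mu(y_\st+\theta y_\dec)}(y_\dec G)\,d\theta,
\]
and $y_\dec G\in\bE^0_\dec$. So the norm on $\bE^0$ is $O(\langle\mu\rangle^{s+1})$. For $G\in\bE^2$ and $\p\in\{\p_t,\nabla,\nabla^2\}$, the function $e^{-i\mu\bar\eta}\p(e^{i\mu\bar\eta}G)$ is $O(\langle\mu\rangle^2\norm G_{\bE^2})$ in $\bE^0$, because $\bar\eta,\nabla\bar\eta\in\bA$. This proves \eqref{exp}.

Now extend $\ff$ from the slab that defines $\norm\cdot_N$ to a function periodic in $x_n$, and expand it in a Fourier series. Then
\[
\ff\circ\fF=\sum_j\ff_j(x')\,e^{i\mu_j(x_n+\Phi_0)}e^{i\mu_j\bar\eta},\qquad\sum_j\langle\mu_j\rangle^{2s+7}\norm{\ff_j}_{H^{s+2}}\lesssim\norm\ff_N .
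\]
The first exponential is $O(\langle\mu_j\rangle^{s+2})$ in $C_b^{s+2}$. By \eqref{exp}, the series and its first two derivatives with respect to $\bar\eta\in\bA$ converge in $\bE^2$, with bound $C\norm\ff_N$. The same argument applies to $\cT$.
\end{proof}

\subsection{Small waves and slow waves}\label{sec:pf2}

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{extest}, $\cE\lesssim\cE_0$, and \eqref{slow} holds if $\varepsilon$ is small. The choice of $\phi$ reduces \eqref{split} to $\Xi=\cL+\cR$. Let $C_1$ bound both the operator $\mathcal S$ of Theorem \ref{thm:evol} and the operator $\cL_0^{-1}:\bY_\st\to\bX_\st$ given by Proposition \ref{prop:reg} with $\lambda=0$. This constant does not depend on $\alpha$, $\gamma$, $\ff$ or $\cT$. By Theorem \ref{thm:nonlin} we may choose $r$, and then $\varepsilon$, so that $C_1\norm{D\cR}\le1/2$ on the ball of radius $2r|\gamma|^{1/2}$ in $\bX$.

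After shrinking $\varepsilon$, the map $X\mapsto-\cL_0^{-1}\cR(X)$ is a contraction of the closed ball of radius $r|\gamma|^{1/2}$ in $\bX_\st$. Its fixed point satisfies $\norm{X_*}_\bX\le2C_1\norm{\cR(0)}_\bY\lesssim\cE_0$. Together with Lemma \ref{lem:low}, this proves the first item.

By the shift principle, $\cR(X_*+X)-\cR(X_*)\in\bY_\dec$ for $X\in\bX_\dec$. If $\norm{X^\ini}_\cD\le\varepsilon|\gamma|^{1/2}$, then
\[
\Psi(X)=\mathcal S\big(\cR(X_*)-\cR(X_*+X),\,X^\ini\big)
\]
is a contraction of the closed ball of radius $r|\gamma|^{1/2}$ in $\bX_\dec$. Its fixed point $X$ gives a global solution with $\norm X_\bX\le2C_1\norm{X^\ini}_\cD$, and for small $\varepsilon$ it lies in the open ball. Lemma \ref{lem:lift} gives the bound and the convergence in $\cD$.

For uniqueness, let $\tilde X$ be another solution that agrees with $X$ on $[0,t_0]$, where $t_0\ge0$. Continue $\tilde X-X$ beyond a time $T>t_0$ by applying Lemma \ref{lem:lift} to its value at $T$. The norm of the resulting element of $\bX_\dec$ tends to zero as $T\downarrow t_0$. Hence, for $T$ near $t_0$, $\tilde X$ agrees on $[0,T]$ with an element of the ball. By the last claim of Theorem \ref{thm:evol}, all iterates of this element under $\Psi$ agree with $\tilde X$ on $[0,T]$. They converge to $X$, so $\tilde X=X$ on $[0,T]$, and therefore for all time.
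\end{proof}

\subsection{The principle of linearized stability}\label{sec:pf1}

\begin{proof}[Proof of Theorem \ref{main1}]
Here $\Xi(0)=0$, so \eqref{split} gives $\Upsilon=\cL+D\cR(0)$ and $\Xi=\Upsilon+\cR_2$, where $\cR_2(X)=\cR(X)-\cR(0)-D\cR(0)X$. By Theorem \ref{thm:nonlin}, for small $X_1,X_2$,
\begin{equation}\label{quad}
\norm{\cR_2(X_1)-\cR_2(X_2)}_\bY\lesssim(\norm{X_1}_\bX+\norm{X_2}_\bX)\norm{X_1-X_2}_\bX .
\end{equation}
By the shift principle, $\cR_2$ maps $\bX_\dec$ to $\bY_\dec$. Under the hypothesis of the first item, Theorem \ref{thm:evol} applies with $\cM=\Upsilon$. Then $X\mapsto\mathcal S(-\cR_2(X),X^\ini)$ is a contraction of a small ball in $\bX_\dec$ when $X^\ini$ is small, and we conclude as in the previous proof.

We turn to the second item. By Theorem \ref{thm:wave}, the supremum $\omega_0$ of the real parts of the eigenvalues is finite. Choose an eigenvalue $\lambda_0$ with $\mu=\Re\lambda_0>2\omega_0/3$, and set $\omega=3\mu/2$, so that $\omega_0<\omega<2\mu$. Let $X_0$ be a corresponding eigenfunction, chosen real if $\lambda_0$ is real.

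We first check that $X_0$ is regular. Its horizontal difference quotients converge in distributions, and their images under $\Upsilon_{\lambda_0}$ are bounded in $V^*_{\lambda_0}$. They are therefore bounded in $\cX_{\lambda_0}$, since otherwise a normalized subsequence would contradict Lemma \ref{lem:compact}. Iterating gives all horizontal derivatives. The vertical argument in Proposition \ref{prop:reg} then gives $w\in H^{s,2}$ and the slip condition, and $\eta\in H^\infty$ because $\lambda_0\neq0$.

Let $I_j=(-j-2,-j)$ for $j\ge0$, and let $\norm\cdot_j$ denote the norm of $\bX_\dec$ or $\bY_\dec$ computed on $I_j$. The linear extension provided by Lemma \ref{lem:lift} shows that \eqref{quad} holds for $\norm\cdot_j$, uniformly in $j$. For functions on $(-\infty,0)$, set
\[
[X]^2=\sum_{j\ge0}e^{2\omega j}\norm X_j^2 .
\]
Given $F$ with $[F]<\infty$, extend it by zero to $t>0$ and solve the resolvent problem along the line $\Re\lambda=\omega$. Proposition \ref{prop:reg} produces $Y=\mathcal S_\omega F$ with $\Upsilon Y=F$ and $[Y]\lesssim[F]$. Here the $L^2$ norm of the surface is controlled because $|\lambda|\ge\omega$.

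Let $X_\delta=\delta\Re(e^{\lambda_0t}X_0)$. If $[Y]\le\delta$, then $\norm{X_\delta+Y}_j\lesssim\delta e^{-\mu j}$. Since $\omega<2\mu$, \eqref{quad} gives $[\cR_2(X_\delta+Y)]\lesssim\delta^2$, with Lipschitz constant $O(\delta)$ in $Y$. For small $\delta$ the map $Y\mapsto-\mathcal S_\omega\cR_2(X_\delta+Y)$ thus has a fixed point with $[Y]\le\delta$.

The function $X=X_\delta+Y$ solves \eqref{flat} on $(-\infty,0]$ and tends to zero in $\cD$ as $t\to-\infty$. It is nonzero, because $e^{\mu j}\norm Y_j\to0$ while $e^{\mu j}\norm{X_\delta}_j$ does not tend to zero.
\end{proof}

\appendix

\section{Analysis tools}

\subsection{Extensions and traces}

Let $Y^r=H^r\cap\dot H^{-1}$, with $\norm\chi_{Y^r}=\norm{|D|^{-1}\chi}_{H^{r+1}}$. Fix a real $\vartheta\in C_c^\infty((-\frac12,\frac12))$ with $\vartheta(0)=1$, and put $\varrho(\xi,x_n)=\vartheta(\langle\xi\rangle(x_n-1))$. Define
\begin{equation}\label{ext}
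\widehat{\bar\eta}=\varrho\,\hat\eta,\qquad\widehat{E\chi}=\big(i\xi|\xi|^{-2}\p_n\varrho,\ \varrho\big)\hat\chi .
\end{equation}
Both extensions vanish for $x_n\le1/2$. On $\Sigma_1$ we have $\bar\eta=\eta$ and $(E\chi)_n=\chi$, and $\diverge E\chi=0$ in $\Omega$. Since $\int_0^1|\p_n^k\varrho|^2dx_n\lesssim\langle\xi\rangle^{2k-1}$,
\begin{equation}\label{extest}
\norm{\bar\eta}_{H^{r,k}}\lesssim\norm\eta_{H^{r+k-1/2}},\qquad\norm{E\chi}_{H^{r,k}}\lesssim\norm\chi_{Y^{r+k-1/2}} .
\end{equation}
If $w$ is solenoidal and $w_n=0$ on $\Sigma_0$, then integrating $\p_n\hat w_n=-i\xi\cdot\hat w'$ and $\p_n|\hat w_n|^2$ over $(0,1)$ gives
\begin{equation}\label{trace}
|\hat w_n(\xi,1)|^2\le\min\{|\xi|^2,2|\xi|\}\norm{\hat w(\xi,\cdot)}_{L^2}^2,\quad\text{so that}\quad\norm{w_n|_{\Sigma_1}}_{Y^{r-1/2}}\lesssim\norm w_{H^{r,0}} .
\end{equation}

\subsection{Two Fourier estimates}

\begin{lem}\label{lem:int}
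For all $\tau\in\R$ and $\gamma\ne0$,
\[
\int_{B(0,2)}\frac{|\xi|^2}{(\tau-\gamma\xi_1)^2+|\xi|^4}\,d\xi\le\frac{C(d)}{|\gamma|} .
\]
\end{lem}

\begin{proof}
It suffices to bound the integral in $\xi_1$ uniformly in the other variables. Let $\xi_*=(\tau/\gamma,\xi_2,\dots,\xi_d)$ and $\ell=|\xi-\xi_*|$, so that $|\tau-\gamma\xi_1|=|\gamma|\ell$. Where $\ell\le|\xi_*|/2$ we have $|\xi|\asymp|\xi_*|$, and the integrand is at most $C|\xi_*|^2/(\gamma^2\ell^2+|\xi_*|^4)$. Elsewhere $|\xi|\le3\ell$, and the integrand is at most $\min\{9\gamma^{-2},\xi_1^{-2}\}$. Both bounds have integral $C/|\gamma|$ in $\xi_1$.
\end{proof}

\begin{lem}\label{lem:heat}
Let $\mathcal K=|D|^2\Lambda^{-1}$. If $\eta(0)\in H^{s+2}$ and $(D_t+\mathcal K)\eta=\chi\in L^2_tY^{s+3/2}$, then $\eta\in C_0([0,\infty);H^{s+2})$ and
\[
\norm\eta_{L^\infty_tH^{s+2}}+\norm{\nabla\eta}_{L^2_tH^{s+3/2}}\lesssim\norm{\eta(0)}_{H^{s+2}}+\norm\chi_{L^2_tY^{s+3/2}} .
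\]
\end{lem}

\begin{proof}
For almost every $\xi$ we have
\[
\p_t|\hat\eta|^2+|\xi|^2\langle\xi\rangle^{-1}|\hat\eta|^2\le|\xi|^{-2}\langle\xi\rangle|\hat\chi|^2,
\]
and hence $\hat\eta(t,\xi)\to0$ as $t\to\infty$. Multiply by $\langle\xi\rangle^{2s+4}$ and integrate to obtain the estimate. Continuity and decay follow by dominated convergence.
\end{proof}

\end{document}
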